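\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The planar Ericksen-Leslie system without viscosity]{Global regularity for the planar Ericksen-Leslie system without viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global regularity for large data of the two dimensional Ericksen-Leslie system with in-plane director, arbitrary Frank constants and no viscosity, so that director relaxation is the only source of dissipation. The result covers tumbling and flow-aligning materials, excluding only the borderline between them, and gives the inviscid limit on every finite time interval. In the tumbling case we also prove global well-posedness in the energy space and instantaneous smoothing. For equal Frank constants, these last conclusions also hold with viscosity and without relaxation.
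\end{abstract}

\maketitle

\section{Introduction}

\subsection{Ericksen-Leslie system}

In the theory of Ericksen \cite{Er} and Leslie \cite{Les}, a nematic liquid crystal has a velocity $v$ and a unit director $n$, which obey
\begin{equation}\label{EL}
\left\{\begin{array}{l}
v_t+v\cdot\nabla v+\nabla p=\nu\Delta v+\nabla\cdot(\sigma^L+\sigma^E),\qquad \nabla\cdot v=0,\\[2pt]
n\times(h-\gamma_1N-\gamma_2Dn)=0 .
\end{array}\right.
\end{equation}
Our conventions are $(\nabla v)_{ij}=\partial_iv_j$ and $(\nabla\cdot\sigma)_j=\partial_i\sigma_{ij}$. The matrices $D$ and $\Omega$ are the symmetric and antisymmetric parts of $\nabla v$, and $N=D_tn+\Omega n$ with $D_t=\partial_t+v\cdot\nabla$. The Leslie stress is
\[
\sigma^L=\alpha_1(n\cdot Dn)\,n\otimes n+\alpha_2\,n\otimes N+\alpha_3\,N\otimes n+\alpha_4D+\alpha_5\,n\otimes Dn+\alpha_6\,Dn\otimes n .
\]
The Ericksen stress $\sigma^E_{ij}=-\frac{\partial W}{\partial(\partial_in)}\cdot\partial_jn$ and the molecular field $h=-\delta W/\delta n$ come from the Oseen-Frank density
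\[
W=k_1(\dv n)^2+k_2|n\times(\nabla\times n)|^2+k_3(n\cdot\nabla\times n)^2+k_4\big(\operatorname{tr}(\nabla n)^2-(\dv n)^2\big),
\]
where $k_1,k_2,k_3>0$ are numbered as in \cite{WW}. We assume the usual relations, including Parodi's:
\begin{equation}\label{Parodi}
\gamma_1=\alpha_3-\alpha_2>0,\qquad \gamma_2=\alpha_6-\alpha_5=\alpha_2+\alpha_3 .
\end{equation}
Set
\[
\mu_1=\frac1{\gamma_1},\quad \mu=-\frac{\gamma_2}{\gamma_1},\quad
\beta_1=\alpha_1+\frac{\gamma_2^2}{\gamma_1},\quad \beta_2=\alpha_4,\quad \beta_3=\alpha_5+\alpha_6-\frac{\gamma_2^2}{\gamma_1}.
\]
The material is called \emph{tumbling} if $|\mu|<1$ and \emph{flow-aligning} if $|\mu|>1$.

We study planar flows. Thus $x\in\R^2$, $v\in\R^2$ and $n=(\cos\theta,\sin\theta)$. Let $m=(-\sin\theta,\cos\theta)$ and
\begin{gather*}
A=2k_1\,m\otimes m+2k_2\,n\otimes n,\qquad s_0=\tfrac{1+\mu}2\,n\otimes m-\tfrac{1-\mu}2\,m\otimes n,\\
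s_1=\tfrac12(n\otimes n-m\otimes m),\qquad s_2=\tfrac12(n\otimes m+m\otimes n),\\
S_i=s_i:\nabla v\quad(i=0,1,2),\qquad H=\dv(A\nabla\theta)-\tfrac12A'(\theta)\nabla\theta\cdot\nabla\theta .
\end{gather*}
By Lemma \ref{reduction}, the system \eqref{EL} then becomes
\begin{equation}\label{P}
\left\{\begin{array}{l}
D_tv+\nabla p=F:=\nabla\cdot(\nu_1S_1s_1+\nu_2S_2s_2-Hs_0)-H\nabla\theta,\qquad \nabla\cdot v=0,\\[2pt]
D_t\theta=S_0+\mu_1H,
\end{array}\right.
\end{equation}
where
\begin{equation}\label{nu}
\nu_1=4\nu+\beta_1+2\beta_2+\beta_3,\qquad \nu_2=4\nu+2\beta_2+\beta_3 .
\end{equation}
Energy is dissipated at the rate $\int(\nu_1S_1^2+\nu_2S_2^2+\mu_1H^2)\,dx$, so the physical constraint is $\nu_1,\nu_2\ge0$. We call the system \emph{inviscid} if $\nu_1=\nu_2=0$, for example if $\nu=\beta_1=\beta_2=\beta_3=0$. The Leslie stress is then reduced to its reversible part $-Hs_0$, and the energy law controls no derivative of $v$.

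\subsection{Main results}

The analysis of \eqref{EL} began with the work of Lin and Liu \cite{LL} on its Ginzburg-Landau approximation. For $\mathbb S^2$-valued directors in two dimensions, global weak solutions with finitely many singular times were constructed by Lin-Lin-Wang \cite{LLW} and Hong \cite{Hong} for the simplified system, and by Hong-Xin \cite{HX} for general $W$. The Leslie stress was included by Huang-Lin-Wang \cite{HLW} and Wang-Wang \cite{WW}. See \cite{WZZ} for the local theory and \cite{LTX,WWZ} for uniqueness. Large global strong solutions were obtained in \cite{LLZ} for the simplified system under an angle condition, and in \cite{Wu} for a planar system with Leslie stress and isotropic elasticity. All these results rely on a strictly positive viscosity. The inviscid limit has been justified for the simplified system on short time intervals \cite{GGX}.

There is a well-known obstacle to removing the viscosity for large data. If one puts $A=I$, $\nu_1=\nu_2=0$ and deletes $s_0$ and $S_0$ from \eqref{P}, one obtains the inviscid simplified system. This is the two dimensional inviscid resistive MHD system, with magnetic field $\nabla^\perp\theta$. It has a global $H^1$ bound \cite{LZ,CW}, and it is globally regular when the magnetic diffusion is strengthened to $(-\Delta)^\beta$ with $\beta>1$ \cite{CWY,JZ}. For $\beta=1$, global regularity is a long-standing open problem. So is the companion problem with viscosity and no resistivity; see \cite{JXY}.

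Our first result shows that, for the coupling prescribed by Ericksen and Leslie, viscosity is not needed.

\begin{theorem}\label{thm:smooth}
Let $k_1,k_2,\mu_1>0$ and $\nu_1,\nu_2\ge0$, and assume that
\begin{equation}\label{nondeg}
|\mu|\neq1\quad\text{or}\quad \nu_1+\nu_2>0 .
\end{equation}
Let $s\ge3$ be an integer, $(v_0,\nabla\theta_0)\in H^s(\R^2)$ and $\dv v_0=0$. Then \eqref{P} has a unique global solution with these data such that, for every $T<\infty$,
\[
(v,\nabla\theta)\in L^\infty(0,T;H^s),\qquad \nabla^2\theta\in L^2(0,T;H^s).
\]
If $|\mu|\ne1$, these bounds are uniform for $(\nu_1,\nu_2)$ in bounded sets, and the inviscid solution $(v^0,\theta^0)$ with the same data satisfies
\begin{equation}\label{rate}
\sup_{0\le t\le T}\big(\|v-v^0\|_{L^2}+\|\theta-\theta^0\|_{H^1}\big)\le C_T(\nu_1+\nu_2).
\end{equation}
\end{theorem}

Our second result concerns data that only have finite energy. By a \emph{weak solution} we mean a distributional solution of \eqref{P} with
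$(v,\nabla\theta)\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ for all $T$. We also allow $\mu_1=0$ in \eqref{P}. The director is then transported and rotated by the flow, without relaxation.

\begin{theorem}\label{thm:weak}
Let $|\mu|<1$ and $k_1,k_2>0$, and assume one of the following:
\begin{enumerate}
\item[(i)] $\mu_1>0$ and $\nu_1,\nu_2\ge0$;
\item[(ii)] $\mu_1=0$, $\nu_1,\nu_2>0$ and $k_1=k_2$.
\end{enumerate}
For all $(v_0,\nabla\theta_0)\in L^2(\R^2)$ with $\dv v_0=0$, the system \eqref{P} has a unique global weak solution. This solution satisfies $(v,\nabla\theta)\in C([0,\infty);L^2)$ and the energy identity, and it is smooth for $t>0$. Moreover,
\begin{equation}\label{smoothing}
\int_0^\infty\|(\nabla v,\nabla^2\theta)\|_{L^2}^2\,dt\le C,\qquad
\|\nabla^k(v,\nabla\theta)(t)\|_{L^2}\le C_k\,t^{-k/2}\quad(k\ge1,\ t>0).
\end{equation}
The constants depend on the data only through their energy.
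\end{theorem}

Thus an inviscid tumbling nematic in the plane has the same well-posedness theory as the two dimensional Navier-Stokes equations.

The mechanism is visible in the linearization. Write $v=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi)$. Then $S_i=a_i:\nabla^2\psi$, where
\begin{equation}\label{ai}
a_0=\tfrac{1+\mu}2\,n\otimes n+\tfrac{1-\mu}2\,m\otimes m,\qquad a_1=-s_2,\qquad a_2=s_1 .
\end{equation}
Take $A=I$, $\mu_1=1$ and $\nu_1=\nu_2=0$. Near a constant state, \eqref{P} linearizes to
\[
\theta_{tt}-\Delta\theta_t+(a_0:\nabla^2)^2\theta=0 .
\]
For $|\mu|<1$ this is a structurally damped plate equation, which is parabolic \cite{CT}. For $|\mu|>1$, the operator $a_0:\nabla^2$ is a wave operator and the system is not parabolic. Indeed, if $\theta$ is constant and $a_0\xi\cdot\xi=0$, then $\psi=f(\xi\cdot x)$ is a steady solution for an arbitrary profile $f$.

The nonlinear proof has three parts. First, a maximum principle shows that $H$ controls $\nabla^2\theta$ for arbitrary Frank constants and arbitrarily large energy. This leads to a global $H^1$ bound, the analogue of the bound in \cite{LZ,CW}. Next, we recover dissipation for $S_0$ from compensating functionals, in the spirit of Shizuta-Kawashima \cite{SK}. Finally, when $|\mu|>1$, we show that a bound on a wave operator applied to $\psi$ controls the growth of the vorticity gradient (Lemma \ref{null}). This last step is related to the treatment of mixed partial dissipation in \cite{CW}. Here, however, only one scalar is dissipated, and the two distinguished directions rotate with the unknown director. For uniqueness of weak solutions we work one derivative below the energy, as in \cite{LTX}.

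\begin{remark}
We do not settle the MHD problems, which lack the term $s_0$. Nor do we treat three dimensional flows, or directors that leave the plane; the hidden dissipation vanishes where $n$ is normal to the plane. In the one case excluded by \eqref{nondeg}, the global $H^1$ bound of Proposition \ref{H1} still holds, but we do not know whether solutions remain smooth.
\end{remark}

Section 2 contains the reduction to \eqref{P}, the energy law and the elliptic estimates. Theorem \ref{thm:smooth} is proved in Section 3 and Theorem \ref{thm:weak} in Section 4.

\section{Basic energy-dissipation law}

We write $\|\cdot\|_p$ for the norm of $L^p(\R^2)$, $\|\cdot\|=\|\cdot\|_2$, $\omega=\Delta\psi$, and $\mathbb P$ for the Leray projection. A \emph{smooth solution} is one with $(v,\nabla\theta)\in C([0,T];H^k)$ for every $k$. The constants $C,c>0$ may depend on the coefficients, the order of differentiation, and an upper bound for the initial energy. Unless stated otherwise, they are uniform for $(\nu_1,\nu_2)$ in bounded subsets of $[0,\infty)^2$.

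\begin{lemma}\label{reduction}
For planar flows, \eqref{EL} is equivalent to \eqref{P}, up to a change of pressure.
\end{lemma}

\begin{proof}
For planar $n$ we have $W=\frac12A\nabla\theta\cdot\nabla\theta$. The field $h$ lies in the plane, $m\cdot h=H$, and
\begin{equation}\label{Ericksen}
\sigma^E=-A\nabla\theta\otimes\nabla\theta,\qquad \nabla\cdot\sigma^E=-H\nabla\theta-\nabla W .
\end{equation}
Also $D=2S_1s_1+2S_2s_2$, $Dn=S_1n+S_2m$, $N=(D_t\theta-\frac\omega2)m$ and $S_0=\frac\omega2+\mu S_2$. The director equation reads $\gamma_1(D_t\theta-\frac\omega2)=H-\gamma_2S_2$, which is the second line of \eqref{P}.

By \eqref{Parodi}, $\alpha_2\,n\otimes m+\alpha_3\,m\otimes n=-\gamma_1s_0$. Hence
\[
\sigma^L=(\beta_1+\beta_3)S_1\,n\otimes n+\beta_2D+S_2(\alpha_5\,n\otimes m+\alpha_6\,m\otimes n+\gamma_2s_0)-Hs_0 .
\]
The matrix multiplying $S_2$ equals $\beta_3s_2$. Since $n\otimes n=s_1+\frac12I$ and $\Delta v=2\nabla\cdot D$, the first line of \eqref{P} follows.
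\end{proof}

\begin{proposition}
Let $E_0=\frac12\int(|v|^2+A\nabla\theta\cdot\nabla\theta)\,dx$. Smooth solutions of \eqref{P} satisfy
\begin{equation}\label{law}
\frac{d}{dt}E_0+\mu_1\|H\|^2+\nu_1\|S_1\|^2+\nu_2\|S_2\|^2=0 .
\end{equation}
\end{proposition}

\begin{proof}
The derivative of the kinetic energy is $-\sum_{i=1,2}\nu_i\|S_i\|^2+\int H(S_0-v\cdot\nabla\theta)$. The derivative of the elastic energy is $-\int H\theta_t=-\int H(S_0-v\cdot\nabla\theta+\mu_1H)$.
\end{proof}

The next estimates require no regularity of $\theta$.

\begin{lemma}\label{Bernstein}
If $\nabla f\in H^1$, then
\begin{gather}
\|\nabla^2f\|\le C\|A:\nabla^2f\|,\qquad \|a_1:\nabla^2f\|^2+\|a_2:\nabla^2f\|^2=\tfrac14\|\Delta f\|^2,\label{B1}\\
\int\Delta f\;(a_0:\nabla^2f)\ge\frac{1-|\mu|}2\|\Delta f\|^2 .\label{B2}
\end{gather}
\end{lemma}

\begin{proof}
Let $f_{nn},f_{nm},f_{mm}$ be the components of $\nabla^2f$ in the frame $(n,m)$. Since $\int\det\nabla^2f=0$, we have $\int f_{nn}f_{mm}=\int f_{nm}^2$. Expanding the squares gives \eqref{B1}. Since $a_0=\frac12I+\mu a_2$, \eqref{B2} follows.
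\end{proof}

\begin{lemma}\label{elliptic}
If $\nabla\theta\in H^k$ for all $k$, then $\|\nabla^2\theta\|\le C\|H\|$, where $C$ depends only on $k_1$, $k_2$ and an upper bound for $\|\nabla\theta\|$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{Hform}
H=A:\nabla^2\theta+\tfrac12(\partial_iA_{ij})\partial_j\theta .
\end{equation}
Regard this as a linear, uniformly elliptic equation for $\theta$ whose drift is bounded in $L^2$. The Alexandrov-Bakelman-Pucci estimate \cite[Theorem 9.1]{GT} and scaling give, on every disc,
\[
\osc_{B_\rho}\theta\le\osc_{\partial B_\rho}\theta+C\rho\|H\| .
\]
On the other hand, $(\osc_{\partial B_\rho}\theta)^2\le2\pi\rho\int_{\partial B_\rho}|\nabla\theta|^2$. Hence, for $r<R$ and any centre,
\[
\min_{r\le\rho\le R}(\osc_{\partial B_\rho}\theta)^2\le\frac{2\pi\|\nabla\theta\|^2}{\log(R/r)} .
\]
Given $\eps,\eta>0$, take $R=\eps/(\|H\|+\eta)$ and $r=\kappa R$, where $\kappa$ is so small that the right side is at most $\eps^2$. Then $\osc\theta\le C\eps$ on every disc of radius $r$.

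Let $\theta_r$ be the mollification of $\theta$ at scale $r$. The inequality $\|\nabla f\|_4^2\le C\|f\|_\infty\|\nabla^2f\|$ and Young's convolution inequality give
\[
\|\nabla\theta\|_4^2\le2\|\nabla(\theta-\theta_r)\|_4^2+2\|\nabla\theta_r\|_4^2\le C\eps\|\nabla^2\theta\|+Cr^{-1}\|\nabla\theta\|^2 .
\]
By \eqref{Hform} and \eqref{B1}, $\|\nabla^2\theta\|\le C\|H\|+C\|\nabla\theta\|_4^2$. Fix $\eps$ small and let $\eta\to0$.
\end{proof}

\section{Global well-posedness, uniqueness and inviscid limit}

In this section $\mu_1>0$. Ladyzhenskaya's inequality and interpolation give
$\|\nabla^if\|_4\le C\|f\|^{1-\tau}\|\nabla^lf\|^{\tau}$ for $0\le i<l$, with $\tau=(i+\frac12)/l$. In particular, for vector-valued $f$,
\begin{equation}\label{bilinear}
\|\nabla^if\|_4\|\nabla^jf\|_4\le C\|f\|\,\|\nabla^{i+j+1}f\|\qquad(i,j\ge0).
\end{equation}
We also use the Brezis-Gallouet inequality \cite{BG},
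\begin{equation}\label{BG}
\|f\|_\infty\le C(1+\|f\|_{H^1})\log^{1/2}(e+\|\nabla^2f\|^2),
\end{equation}
and the elementary inequality
\begin{equation}\label{log}
x\log(e+y)\le\eps y+x\log(e+x/\eps)\qquad(x,y\ge0,\ \eps>0).
\end{equation}

\subsection{Uniform energy estimates}

Let $(v,\theta)$ be a smooth solution. Sums over $|\alpha|=k$ run over ordered strings of $k$ indices. For $k\ge0$ put
\begin{gather*}
E_k=\frac12\sum_{|\alpha|=k}\int\big(|\partial^\alpha v|^2+A\nabla\partial^\alpha\theta\cdot\nabla\partial^\alpha\theta\big),\qquad
\cD_k=\|\nabla^{k+2}\theta\|^2+\sum_{i=1,2}\nu_i\|\nabla^kS_i\|^2,\\
T_k=\sum_{|\alpha|=k}\int\partial^\alpha(v\cdot\nabla v)\cdot\partial^\alpha v .
\end{gather*}
Put also
\[
\Lambda_1=\|\nabla\theta\|_\infty^2+\cD_0,\qquad \Lambda=\Lambda_1+E_1,\qquad \Lambda_k=\Lambda\quad(k\ge2).
\]
By \eqref{law} and Lemma \ref{elliptic},
\begin{equation}\label{D0}
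\sup_{[0,T]}E_0+\int_0^T\cD_0\,dt\le C,
\end{equation}
with $C$ independent of $T$. In two dimensions,
\begin{equation}\label{T}
T_1=\int\omega\,(v\cdot\nabla\omega)=0,\qquad T_2=\int(\partial_jv\cdot\nabla\omega)\,\partial_j\omega .
\end{equation}
For $k\ge1$, the usual commutator estimate and \eqref{bilinear} give, respectively,
\begin{equation}\label{Tk}
|T_k|\le C\|\nabla v\|_\infty E_k,\qquad |T_k|\le C(E_1E_kE_{k+1})^{1/2}.
\end{equation}

Let $\Theta=(\theta,\cos2\theta,\sin2\theta)$. The matrices $A,s_i,a_i$ are affine functions of its last two components, so all commutators below are bilinear. Set
\[
U=(v,\nabla\Theta),\qquad V=(\nabla^2\Theta,\ H,\ \nu_1S_1,\ \nu_2S_2).
\]
We write $R_k$ and $Q_k$ for any quantities that satisfy
\begin{align*}
|R_k|&\le C\sum_{\substack{a,b\ge1\\a+b=k+1}}|\nabla^a\Theta||\nabla^bv|+C\sum_{\substack{a,b\ge1\\a+b=k+2}}|\nabla^a\Theta||\nabla^b\Theta|,\\
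|Q_k|&\le C\sum_{\substack{a\ge1,\ b\ge0\\a+b=k+1}}|\nabla^a\Theta||\nabla^bV| .
\end{align*}

\begin{lemma}\label{products}
For $k\ge0$ we have $cE_k\le\|\nabla^kU\|^2\le CE_k$ and
\[
\|\nabla^kV\|^2\le C\cD_k,\qquad \cD_k+\sum_{i=0}^2\|\nabla^kS_i\|^2\le CE_{k+1},\qquad \|Q_k\|^2\le C\Lambda_1\cD_k .
\]
For $k\ge1$ we have $\|R_k\|^2\le C\Lambda_kE_k$.
\end{lemma}

\begin{proof}
Let $z=e^{2i\theta}$, so that $\nabla z=2iz\nabla\theta$. For $j\ge2$, Leibniz' rule, interpolation and the bound $\|\nabla\theta\|\le C$ give
\[
\|\nabla^jz\|\le C\|\nabla^j\theta\|+C\sum_{a=1}^{j-1}\|\nabla^az\|_4\|\nabla^{j-a}\theta\|_4
\le C\|\nabla^j\theta\|+C\sum_{a=1}^{j-1}\|\nabla^jz\|^{\tau_a}\|\nabla^j\theta\|^{1-\tau_a},
\]
where $\tau_a=(a-\frac12)/(j-1)\in(0,1)$. Hence $\|\nabla^j\Theta\|\le C\|\nabla^j\theta\|$ for all $j\ge1$, which proves the first claim. Leibniz' rule and \eqref{bilinear}, with $f=\nabla\Theta$ or $f=U$, now give $\|\nabla^kH\|\le C\|\nabla^{k+2}\theta\|$ and $\|\nabla^kS_i\|\le C\|\nabla^{k+1}U\|$. These imply the next two claims.

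In $Q_k$, the term with $a=1$ has norm at most $C\|\nabla\theta\|_\infty\|\nabla^kV\|$. The other terms have norm at most $C\|V\|\|\nabla^kV\|$, by \eqref{bilinear} with $f=V$.

In $R_k$, a term containing the factor $|\nabla\Theta|$ has norm at most $C\|\nabla\theta\|_\infty\|\nabla^kU\|$. Other terms occur only if $k\ge2$. They have norm at most $C\|\nabla U\|\|\nabla^kU\|$, by \eqref{bilinear} with $f=\nabla U$.
\end{proof}

Write $L\phi=\dv(A\nabla\phi)$.

\begin{lemma}\label{energyk}
For $k\ge1$,
\begin{equation}\label{raw}
\frac d{dt}E_k+\mu_1\sum_{|\alpha|=k}\|L\partial^\alpha\theta\|^2+\sum_{i=1,2}\nu_i\|\nabla^kS_i\|^2
\le|T_k|+C(\Lambda_kE_k\cD_k)^{1/2}+C\Lambda_kE_k,
\end{equation}
where $C$ stays bounded as $\mu_1\to0$. Consequently, for fixed $\mu_1>0$,
\begin{equation}\label{Ek}
\frac d{dt}E_k+c\,\cD_k\le|T_k|+C\Lambda_kE_k .
\end{equation}
\end{lemma}

\begin{proof}
Let $|\alpha|=k$, $\phi=\partial^\alpha\theta$ and $w=\partial^\alpha v$. By \eqref{Hform}, $\partial^\alpha H-L\phi$ is a sum, with constant coefficients, of products $\nabla^a\Theta\,\nabla^b\Theta$ with $a,b\ge1$ and $a+b=k+2$. It is therefore of type $R_k$, and its gradient is of type $Q_k$. Differentiating \eqref{P}, we obtain
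\begin{align}
D_t\phi&=s_0:\nabla w+\mu_1L\phi+R_k,\label{dphi}\\
\partial^\alpha F&=\nabla\cdot\Big(\sum_{i=1,2}\nu_i(\partial^\alpha S_i)s_i-(L\phi)s_0\Big)+Q_k+O(|\nabla\theta||R_k|).\label{dF}
\end{align}
Since $D_t\nabla\phi=\nabla D_t\phi-(\nabla v)\nabla\phi$ and $|D_tA|\le C(|\nabla v|+|H|)$,
\[
\frac12\frac d{dt}\int A\nabla\phi\cdot\nabla\phi=-\int L\phi\,D_t\phi+O\Big(\int(|\nabla v|+|H|)|\nabla\phi|^2\Big).
\]
The last integral is at most $CE_1^{1/2}\|\nabla^{k+1}\theta\|\cD_k^{1/2}$. This is at most $C(\Lambda_kE_k\cD_k)^{1/2}$; for $k=1$ we use $\|\nabla^2\theta\|^2\le\cD_0$. For the velocity,
\[
\frac12\frac d{dt}\|\nabla^kv\|^2+T_k=\sum_{|\alpha|=k}\int w\cdot\partial^\alpha F .
\]
Add these identities and insert \eqref{dphi} and \eqref{dF}. The two terms $\int L\phi\,(s_0:\nabla w)$ cancel. Since $s_i:\nabla w=\partial^\alpha S_i+R_k$ and $L\phi=A:\nabla^2\phi+R_k$, Lemma \ref{products} bounds all the remaining errors as in \eqref{raw}. Finally, $\|\nabla^2\phi\|\le C\|L\phi\|+C\|R_k\|$ by \eqref{B1}, and \eqref{Ek} follows from Young's inequality.
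\end{proof}

The next lemma produces dissipation for the velocity, for every value of $\mu$. Define
\[
X_k=\sum_{|\beta|=k-1}\int\Delta\partial^\beta\theta\;(s_0:\nabla\partial^\beta v),\qquad\text{so that}\quad|X_k|\le CE_k .
\]

\begin{lemma}\label{cross}
For $k\ge1$,
\begin{equation}\label{Xk}
\frac d{dt}X_k+\frac12\|\nabla^kS_0\|^2\le C(\cD_k+\Lambda E_k).
\end{equation}
\end{lemma}

\begin{proof}
Let $|\beta|=k-1$, $\phi=\partial^\beta\theta$, $w=\partial^\beta v$ and $G=s_0:\nabla w$. Put $K^2=\cD_k+\Lambda E_k$. Call a term \emph{harmless} if it is bounded by $CK(K+\|\nabla^kS_0\|)$. It suffices to show that
\[
\int G\,D_t\Delta\phi+\int\Delta\phi\,D_tG=-\|\nabla\partial^\beta S_0\|^2+\text{harmless terms}.
\]

\emph{Step 1. The first integral.} We have $\nabla G=\nabla\partial^\beta S_0+R_k$ and
\[
D_t\Delta\phi=\partial_j(D_t\partial_j\phi)-\partial_jv\cdot\nabla\partial_j\phi,\qquad
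D_t\partial_j\phi=\partial_j\partial^\beta(S_0+\mu_1H)+R_k .
\]
After an integration by parts, $\partial_j(D_t\partial_j\phi)$ contributes $-\|\nabla\partial^\beta S_0\|^2$ and harmless terms. The other contribution is harmless too, because
\[
\int|\nabla v||\nabla^2\phi||G|\le C(E_1E_k)^{1/2}\|\nabla^3\phi\|^{1/2}\|\nabla G\|^{1/2}.
\]

\emph{Step 2. The acceleration.} We claim that $\|D_tw\|\le CK$. Write $D_tv=\mathbb PF-\nabla p_0$, where $\Delta p_0=2\det\nabla v$. Then
\[
D_tw=\mathbb P\partial^\beta F-\nabla\partial^\beta p_0-[\partial^\beta,v\cdot\nabla]v .
\]
We have $|\partial^\beta F|\le C|\nabla^kV|+|Q_{k-1}|$, so $\|\partial^\beta F\|\le CK$ by Lemma \ref{products}. The other two terms have norm at most $C\|\nabla v\|\|\nabla^kv\|\le CK$. For $k\ge2$ this follows from \eqref{bilinear} and the $L^2$ boundedness of the Riesz transforms. For $k=1$ there is no commutator, and $\|\nabla p_0\|\le C\|\nabla v\|^2$ is Wente's inequality \cite{Wen}.

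\emph{Step 3. The second integral.} We have
\[
D_tG=(D_ts_0):\nabla w+s_0:\nabla D_tw-(s_0)_{ij}\,\partial_iv_l\,\partial_lw_j .
\]
Let $f=(\nabla^2\theta,S_0,H)$. The first term contributes at most
\[
C\|\nabla^{k-1}f\|_4\|f\|_4\,E_k^{1/2}\le C(E_1E_k)^{1/2}\|\nabla^kf\|,
\]
which is harmless. Since $\|\nabla(s_0\Delta\phi)\|\le CK$, the second term contributes at most $CK^2$, by an integration by parts and Step 2.

If $k=1$, the third term vanishes, because $(\nabla v)^2=-(\det\nabla v)I$ and $s_0$ is trace free. If $k\ge2$, we integrate by parts in $x_l$ and use $\dv v=0$. Its contribution is then at most $CK\|\nabla v\|_4\|w\|_4\le CK\|\nabla v\|\|\nabla^kv\|\le CK^2$.
\end{proof}

Fix $\delta>0$ small and let $\cE_k=E_k+\delta X_k$. Then $\frac12E_k\le\cE_k\le2E_k$, and \eqref{Ek} and \eqref{Xk} give
\begin{equation}\label{combined}
\frac d{dt}\cE_k+c\big(\cD_k+\|\nabla^kS_0\|^2\big)\le|T_k|+C\Lambda E_k .
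\end{equation}

\subsection{Global bounds}

\begin{proposition}\label{H1}
For every $\mu\in\R$, a smooth solution on $[0,T]$ satisfies
\[
\sup_{[0,T]}E_1+\int_0^T\big(\cD_1+\Lambda+\|\nabla S_0\|^2\big)\,dt\le C(T,E_1(0)).
\]
\end{proposition}

\begin{proof}
By \eqref{BG}, $\Lambda_1\le C(1+\cD_0)\log(e+\cD_1)$. Apply \eqref{log} with $x=C(1+\cD_0)E_1\le C(1+E_1)^2$ and $y=\cD_1$. Since $T_1=0$, \eqref{Ek} becomes
\[
\frac d{dt}E_1+c\,\cD_1\le C(1+\cD_0)E_1\log(e+E_1).
\]
By \eqref{D0} and Gronwall's inequality, $\sup E_1$ and $\int\cD_1$ are bounded. Hence so is $\int\Lambda$. Integrating \eqref{Xk} with $k=1$ bounds $\int\|\nabla S_0\|^2$.
\end{proof}

If $|\mu|>1$, the quantity $S_0$ does not control $\nabla v$. The next lemma shows that it does control the nonlinear term $T_2$.

\begin{lemma}\label{null}
Let $e_1,e_2$ be linearly independent combinations of $n$ and $m$ with constant coefficients, and let $S=\nabla^2\psi(e_1,e_2)$. If $E_0+E_1\le M$, then for every $\eps>0$
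\[
|T_2|\le\eps\|\nabla^2S\|^2+C_{\eps,M}\big(1+\|\nabla S\|+\|\nabla\theta\|_\infty\big)E_2\log(e+E_2).
\]
\end{lemma}

\begin{proof}
\emph{Step 1. Components in the moving frame.} In this proof we write
$\psi_{i_1\dots i_l}=\nabla^l\psi(e_{i_1},\dots,e_{i_l})$. These components are symmetric in their indices, and $\psi_{12}=S$. Since $|\nabla e_j|\le C|\nabla\theta|$,
\begin{equation}\label{frame}
e_j\cdot\nabla\psi_{i_1\dots i_l}=\psi_{i_1\dots i_lj}+O(|\nabla\theta||\nabla^l\psi|).
\end{equation}
The matrix $e_1\otimes e_2$ is affine in $(\cos2\theta,\sin2\theta)$. Differentiating $S$ once and twice therefore shows that the mixed components satisfy $|\psi_{12i}|\le CP_3$ and $|\psi_{12ij}|\le CP_4$, where
\[
P_3=|\nabla S|+|\nabla\theta||\nabla v|,\qquad P_4=|\nabla^2S|+|\nabla\theta||\nabla^2v|+|\nabla^2\Theta||\nabla v| .
\]

\emph{Step 2. Structure of $T_2$.} The integrand $(\partial_jv\cdot\nabla\omega)\partial_j\omega$ is linear in $\nabla^2\psi$, quadratic in $\nabla^3\psi$, and invariant under rotations. The frame $(e_1,e_2)$ is a fixed basis rotated by $\theta$. Hence the integrand is a combination, with constant coefficients, of monomials $\psi_{ij}\psi_{abc}\psi_{def}$. A monomial that contains a mixed component is bounded by
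$C(|S||\nabla^2v|^2+|\nabla v||\nabla^2v|P_3)$.

The monomials $\psi_{11}\psi_{111}^2$ and $\psi_{22}\psi_{222}^2$ have coefficient zero. To see this, take $\nabla^2\psi=\xi^{\otimes2}$ and $\nabla^3\psi=\xi^{\otimes3}$, where $\xi$ belongs to the basis dual to $(e_1,e_2)$. Then $\partial_jv=\xi_j\xi^\perp$ is orthogonal to $\nabla\omega=|\xi|^2\xi$, and the integrand vanishes.

Up to exchanging the indices $1$ and $2$, only $\psi_{11}\psi_{111}\psi_{222}$ and $\psi_{11}\psi_{222}^2$ remain. Using \eqref{frame}, we integrate by parts along $e_2$ in the first and along $e_1$ in the second:
\begin{align*}
\int\psi_{11}\psi_{111}\psi_{222}&=-\int\psi_{22}(\psi_{112}\psi_{111}+\psi_{11}\psi_{1112})+O\Big(\int|\nabla\theta||\nabla v|^2|\nabla^2v|\Big),\\
\int\psi_{11}\psi_{222}^2&=-2\int\psi_1\psi_{222}\psi_{1222}+O\Big(\int|\nabla\theta||v||\nabla^2v|^2\Big).
\end{align*}
Every main term now contains a mixed component. We conclude that
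\begin{equation}\label{T2}
|T_2|\le C\int\Big(|S||\nabla^2v|^2+|\nabla v||\nabla^2v|P_3+\big(|\nabla v|^2+|v||\nabla^2v|\big)P_4\Big).
\end{equation}

\emph{Step 3. Estimates.} Constants may now depend on $M$. We have $\|\nabla U\|_4^2\le CE_2^{1/2}$, $\|\nabla S\|^2\le CE_2$ and, by \eqref{BG}, $\|v\|_\infty^2\le C\log(e+E_2)$. Moreover,
\[
\|P_3\|_4\le C\|\nabla S\|^{1/2}\|\nabla^2S\|^{1/2}+C\|\nabla\theta\|_\infty E_2^{1/4},\qquad
\|P_4\|\le\|\nabla^2S\|+C(1+\|\nabla\theta\|_\infty)E_2^{1/2}.
\]
By \eqref{BG} and \eqref{log}, the first term of \eqref{T2} is at most
\[
C\|S\|_\infty E_2\le\eps\|\nabla^2S\|^2+C_\eps(1+\|\nabla S\|)E_2\log(e+E_2).
\]
The second is at most
\[
CE_2^{3/4}\|P_3\|_4\le\eps\|\nabla^2S\|^2+C_\eps\big(\|\nabla S\|^{2/3}+\|\nabla\theta\|_\infty\big)E_2 .
\]
The third is at most
\[
C(1+\|v\|_\infty)E_2^{1/2}\|P_4\|\le\eps\|\nabla^2S\|^2+C_\eps(1+\|\nabla\theta\|_\infty)E_2\log(e+E_2).\qedhere
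\]
\end{proof}

\begin{proposition}\label{Hs}
Assume \eqref{nondeg} and let $s\ge3$. A smooth solution on $[0,T]$ satisfies
\[
\sup_{[0,T]}\|U\|_{H^s}^2+\int_0^T\|\nabla^2\theta\|_{H^s}^2\,dt\le C\big(T,\|(v_0,\nabla\theta_0)\|_{H^s}\big).
\]
The constant depends on a lower bound for $\nu_1+\nu_2$ only when $|\mu|=1$.
\end{proposition}

\begin{proof}
\emph{Step 1. A bound for $\int_0^TE_2\,dt$.} Suppose first that $|\mu|<1$. Applying \eqref{B2} to $f=\partial^\alpha\psi$, we get
\begin{equation}\label{tumbling}
E_{k+1}\le C\big(\cD_k+\|\nabla^kS_0\|^2+\Lambda E_k\big)\qquad(k\ge1).
\end{equation}
With $k=1$, the required bound follows from Proposition \ref{H1}.

If $|\mu|>1$, then $S=S_0$ has the form required in Lemma \ref{null}, with
\[
e_1=\tfrac{1+\mu}2(n+\kappa m),\qquad e_2=n-\kappa m,\qquad\kappa^2=\frac{\mu-1}{\mu+1}>0 .
\]
If $|\mu|=1$, choose $i\in\{1,2\}$ with $\nu_i=\max(\nu_1,\nu_2)>0$ and take $S=S_i$. It also has the required form, since $S_1=-\nabla^2\psi(n,m)$ and $S_2=\frac12\nabla^2\psi(n+m,n-m)$.

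In both cases $\int_0^T\|\nabla S\|^2dt$ is bounded by Proposition \ref{H1}, and the dissipation in \eqref{combined} with $k=2$ controls $\|\nabla^2S\|^2$. Lemma \ref{null} gives
\[
\frac d{dt}\cE_2\le C(1+\Lambda+\|\nabla S\|)\,\cE_2\log(e+\cE_2).
\]
Hence $E_2$ is bounded on $[0,T]$.

\emph{Step 2. Higher derivatives.} By \eqref{Ek} and \eqref{Tk},
\[
\frac d{dt}E_k+c\,\cD_k\le C(\Lambda+\|\nabla v\|_\infty)E_k .
\]
By \eqref{BG}, $\|\nabla v\|_\infty\le C(1+E_1+E_2)\log(e+E_3)$. Taking $k=3$ and using Step 1, we bound $E_3$, and hence $\|\nabla v\|_\infty$. The same inequality then bounds $\sup E_k+\int\cD_k$ for $1\le k\le s$.
\end{proof}

\subsection{Uniqueness}

\begin{lemma}\label{difference}
Let $(v,\theta)$ and $(\tilde v,\tilde\theta)$ solve \eqref{P} on $[0,T]$, with viscosities $\nu_i$ and $\tilde\nu_i$ respectively. Suppose that $(v,\nabla\theta,\tilde v,\nabla\tilde\theta)$ is bounded by $M$ in $L^\infty(0,T;H^3)$. Put $w=v-\tilde v$, $\phi=\theta-\tilde\theta$ and $\eta=\sum_i|\nu_i-\tilde\nu_i|$. If $\phi(0)\in L^2$, then
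\[
\sup_{[0,T]}(\|w\|+\|\phi\|_{H^1})\le C_{M,T}\big(\|w(0)\|+\|\phi(0)\|_{H^1}+\eta\big).
\]
\end{lemma}

\begin{proof}
The operators $D_t,L$ and the matrices $A,s_i$ refer to $(v,\theta)$, and constants may depend on $M$. Since $\phi_t\in L^\infty(0,T;L^2)$, the quantity
\[
J=\tfrac12\int(|w|^2+\phi^2+A\nabla\phi\cdot\nabla\phi)
\]
is finite. By \eqref{Hform}, $H-\tilde H=L\phi+r_0$ with $\|r_0\|\le CJ^{1/2}$ and $\|\nabla r_0\|\le C(J^{1/2}+\|\nabla^2\phi\|)$. Here and below, products such as $\phi\nabla^3\tilde\theta$ and $\phi\nabla^2\tilde v$ are estimated in $L^4\times L^4$. Subtracting the equations gives
\[
D_t\phi=s_0:\nabla w+\mu_1L\phi+r_1,\qquad
D_tw+\nabla\pi=\nabla\cdot\Big(\sum_{i=1,2}\nu_i(s_i:\nabla w)s_i-(L\phi)s_0\Big)+r_2,
\]
where $\|r_1\|\le CJ^{1/2}$ and $\|r_2\|\le C(J^{1/2}+\|\nabla^2\phi\|+\eta)$.

Test these equations with $\phi-L\phi$ and $w$, respectively. The terms $\int L\phi\,(s_0:\nabla w)$ cancel, and $|\int\phi\,(s_0:\nabla w)|\le CJ$ after an integration by parts. Since $\|\nabla^2\phi\|\le C(\|L\phi\|+J^{1/2})$, we obtain
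\[
\frac d{dt}J+\mu_1\|L\phi\|^2\le C(J+\eta^2)+CJ^{1/2}\|L\phi\| .
\]
Gronwall's inequality completes the proof.
\end{proof}

\subsection{Existence}

We use the following result of Wang-Wang \cite[Theorem 1.1]{WW} on $\R^2$. Assume \eqref{Parodi}, $\nu>0$, and that $\beta_2$, $2\beta_2+\beta_3$ and $\beta_1+2\beta_2+\beta_3$ are nonnegative. For $\mathbb S^2$-valued data with $(v_0,\nabla n_0)\in H^{2l}$, $l\ge2$, the system \eqref{EL} has a unique maximal solution with $(v,\nabla n)\in C([0,T^*);H^{2l})$. If $T^*<\infty$, then
\begin{equation}\label{criterion}
\int_0^{T^*}\big(\|\omega\|_\infty+\|\nabla n\|_\infty^2\big)\,dt=\infty .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Suppose first that $\nu_1,\nu_2>0$ and that $(v_0,\nabla\theta_0)\in H^k$ for all $k$. We can realize \eqref{nu} by taking
\[
4\nu=\min(\nu_1,\nu_2),\qquad\beta_2=0,\qquad\beta_3=\nu_2-4\nu,\qquad\beta_1=\nu_1-\nu_2 .
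\]
These values, together with $\gamma_1$ and $\gamma_2$, determine Leslie coefficients to which the quoted result applies. The system is invariant under $n_3\mapsto-n_3$, so by uniqueness the director stays planar. By \eqref{criterion}, $T^*$ does not depend on $l$. We thus have a smooth solution of \eqref{P} on every interval $[0,T]$ with $T<T^*$. Proposition \ref{Hs} and \eqref{criterion} show that $T^*=\infty$.

In general, mollify $v_0$ and $\theta_0$ at scale $\eps$, and replace $\nu_i$ by $\nu_i+\eps$. The resulting global solutions obey the bounds of Proposition \ref{Hs} uniformly in $\eps$. By Lemma \ref{difference}, $(v^\eps,\theta^\eps-\theta_0)$ converges in $C([0,T];L^2\times H^1)$. By interpolation, it converges in $C([0,T];H^{s-1}\times H^s)$. The limit solves \eqref{P} and has the stated bounds. Uniqueness and \eqref{rate} also follow from Lemma \ref{difference}.
\end{proof}

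\section{Global existence of weak solutions}

In this section $|\mu|<1$. The estimates in Section 4.1 concern global smooth solutions. In case (ii) of Theorem \ref{thm:weak}, we prove them for $0<\mu_1\le1$, with constants that depend on $\nu_1,\nu_2>0$ but not on $\mu_1$.

\subsection{A priori regularity estimates}

\begin{lemma}\label{parabolic}
In both cases $\int_0^\infty E_1\,dt\le C$. Moreover, for each $k\ge1$ there is a functional $\cE_k$ such that $\frac12E_k\le\cE_k\le2E_k$ and
\begin{equation}\label{par}
\frac d{dt}\cE_k+cE_{k+1}\le C\Lambda E_k .
\end{equation}
\end{lemma}

\begin{proof}
For $k\ge0$ let $Y_k=\sum_{|\alpha|=k}\int w\cdot\nabla^\perp\phi$, where $w=\partial^\alpha v$ and $\phi=\partial^\alpha\theta$. Then $|Y_k|\le CE_k$. Since $D_t\nabla^\perp\phi=\nabla^\perp D_t\phi+(\nabla^\perp\phi\cdot\nabla)v$,
\begin{equation}\label{Yk}
\frac d{dt}Y_k=\sum_{|\alpha|=k}\int\Big(w\cdot(\nabla^\perp\phi\cdot\nabla)v-\partial^\alpha\omega\,D_t\phi+\nabla^\perp\phi\cdot\big(\partial^\alpha F-[\partial^\alpha,v\cdot\nabla]v\big)\Big).
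\end{equation}
For $k=0$ the first term integrates to zero, and $\nabla^\perp\theta\cdot H\nabla\theta=0$. Therefore
\begin{equation}\label{Y0}
\frac d{dt}Y_0=-\int\omega(S_0+\mu_1H)+\int H\,(a_0:\nabla^2\theta)-\sum_{i=1,2}\nu_i\int S_i\,(a_i:\nabla^2\theta).
\end{equation}

\emph{Case (i).} By \eqref{B2} with $f=\psi$, the identity \eqref{Y0} gives
$\frac d{dt}Y_0+c\|\omega\|^2\le C\cD_0$. Together with \eqref{D0}, this bounds $\int_0^\infty E_1\,dt$. The inequality \eqref{par} follows from \eqref{combined}, \eqref{tumbling} and the second estimate in \eqref{Tk}.

\emph{Case (ii).} By \eqref{law} and \eqref{B1}, $\int_0^\infty\|\nabla v\|^2dt\le C$. Now $H=2k_1\Delta\theta$. Hence \eqref{Y0} and \eqref{B2} with $f=\theta$ give
\[
\frac d{dt}Y_0\ge c\|\nabla^2\theta\|^2-C\|\nabla v\|^2,
\]
which bounds $\int_0^\infty E_1\,dt$.

For $k\ge1$, insert \eqref{dphi} and \eqref{dF} into \eqref{Yk}. The term $-\nabla\cdot((L\phi)s_0)$ contributes
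$2k_1\int\Delta\phi\,(a_0:\nabla^2\phi)\ge c\|\nabla^2\phi\|^2$. By \eqref{bilinear} and Lemma \ref{products}, all the other terms are bounded by
\[
C\big(\|\nabla^{k+1}v\|+(\Lambda E_k)^{1/2}\big)E_{k+1}^{1/2}+C\Lambda E_k .
\]
By \eqref{B1}, $\|\nabla^{k+1}v\|^2\le C\sum_{i=1,2}\|\nabla^kS_i\|^2+C\Lambda E_k$. It follows that
\[
\frac d{dt}Y_k\ge cE_{k+1}-C\sum_{i=1,2}\|\nabla^kS_i\|^2-C\Lambda E_k .
\]
Combining this with \eqref{raw} and \eqref{Tk} proves \eqref{par} for $\cE_k=E_k-\delta Y_k$, with $\delta>0$ small.
\end{proof}

\begin{lemma}\label{decay}
For all $k\ge1$ and $t>0$ we have $E_k(t)\le C_kt^{-k}$.
\end{lemma}

\begin{proof}
The scaling $(v,\theta)\mapsto(\lambda v,\theta)(\lambda x,\lambda^2t)$ preserves \eqref{P} and the initial energy, and multiplies $E_k$ by $\lambda^{2k}$. It therefore suffices to take $t=1$.

By Lemma \ref{parabolic}, $E_1(t_1)\le C$ for some $t_1\in(0,\frac12)$. By \eqref{BG}, $\Lambda\le C(1+E_1)\log(e+E_2)$. Thus \eqref{par} and \eqref{log} give
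\[
\frac d{dt}\cE_1+cE_2\le C(1+E_1)\,\cE_1\log(e+\cE_1).
\]
Since $E_1$ is integrable in time, we obtain $\sup_{[t_1,1]}E_1+\int_{t_1}^1(E_2+\Lambda)\,dt\le C$.

Suppose that $k\ge2$ and $\int_{t_{k-1}}^1E_k\,dt\le C$ for some $t_{k-1}\in[t_1,1-2^{1-k})$. Choose $t_k\in(t_{k-1},1-2^{-k})$ with $E_k(t_k)\le C$. Then \eqref{par} gives $\sup_{[t_k,1]}E_k+\int_{t_k}^1E_{k+1}\,dt\le C$. The lemma follows by induction.
\end{proof}

\subsection{Global existence}

Mollify the data at scale $\eps$, and in case (ii) take $\mu_1=\eps$. Theorem \ref{thm:smooth} provides global smooth solutions. Their initial energies are uniformly bounded, so they satisfy \eqref{smoothing} uniformly in $\eps$, by Lemmas \ref{parabolic} and \ref{decay}. By \eqref{Ericksen},
\begin{equation}\label{divform}
v_t=\mathbb P\,\nabla\cdot\big(\nu_1S_1s_1+\nu_2S_2s_2-Hs_0+\sigma^E-v\otimes v\big).
\end{equation}
Since $\|U\|_4^4\le CE_1$, the derivatives $v^\eps_t$ and $\theta^\eps_t$ are bounded in $L^2(0,\infty;H^{-1})$ and $L^2(0,\infty;L^2)$, respectively. Away from $t=0$, the equations and \eqref{smoothing} bound all space and time derivatives.

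A subsequence therefore converges in $C^\infty_{\rm loc}(\R^2\times(0,\infty))$ to a solution of \eqref{P} that satisfies \eqref{smoothing}. The bounds on the time derivatives show that it attains the initial data. Locally in time, $(v,\nabla\theta)$ lies in $L^2H^1$ and has its time derivative in $L^2H^{-1}$. Hence $(v,\nabla\theta)\in C([0,\infty);L^2)$. The identity \eqref{law} holds for $t>0$, and its integrated form extends to $t=0$ by continuity.

\subsection{Uniqueness}

Let $(v,\theta)$ and $(\tilde v,\tilde\theta)$ be weak solutions on $[0,T]$ with the same data. Put
\[
P=\|\nabla U\|+\|\nabla\tilde U\|\in L^2(0,T).
\]
Then $\|U\|_4^2+\|\tilde U\|_4^2+\|\theta_t\|\le CP$. Let $\phi=\theta-\tilde\theta$. By \eqref{divform}, $v-\tilde v=\nabla^\perp\chi$ with $\chi\in H^1(0,T;L^2)$ and $\chi(0)=0$. Thus
\[
Z=(\phi,\chi)\in H^1(0,T;L^2)\cap L^2(0,T;H^2),\qquad Z(0)=0 .
\]

\emph{Step 1. The equation for the difference.} Let $\mathcal R_j=\partial_j(-\Delta)^{-1/2}$. For a matrix $a=a(\theta)$ put $\hat a=-a_{ij}\mathcal R_i\mathcal R_j$, so that $a:\nabla^2f=\hat a\Delta f$. From \eqref{P}, \eqref{Hform} and \eqref{divform},
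\[
\phi_t=\hat a_0\Delta\chi+\mu_1\hat A\Delta\phi+r_1,\qquad
\chi_t=-\hat a_0^*\hat A\Delta\phi+\sum_{i=1,2}\nu_i\,\hat a_i^*\hat a_i\Delta\chi+r_2 .
\]
Here $r_1$ and $r_2$ are sums of functions bounded by
\[
C|\phi|\big(|\nabla\tilde U|+|\tilde U|^2\big)+C\big(|U|+|\tilde U|\big)|\nabla Z|,
\]
and of double Riesz transforms of such functions. Hence
\[
\|r_1\|_{4/3}+\|r_2\|_{4/3}\le C\big(P\|Z\|_4+P^{1/2}\|\nabla Z\|\big).
\]

\emph{Step 2. Commutators.} Calder\'on's commutator theorem \cite{Cal} gives
\[
\|\nabla[\mathcal R_j,b]g\|\le C\|\nabla b\|_4\|g\|_4 .
\]
Let $B$ be a finite product of Riesz transforms and multiplications by trigonometric polynomials in $\theta$. Let $B'$ be the product of the same factors in any order. Leibniz' rule and Calder\'on's estimate give $\|\nabla B^*g-(B')^*\nabla g\|\le C\|\nabla\theta\|_4\|g\|_4$. Therefore, for $f,g\in\{\phi,\chi\}$,
\begin{equation}\label{symbol}
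\langle B\Delta f,g\rangle=-\langle B'\nabla f,\nabla g\rangle+O(\mathcal N),\qquad
\mathcal N=P\|Z\|_4^2+P^{1/2}\|Z\|_4\|\nabla Z\| .
\end{equation}

\emph{Step 3. The energy of the difference.} Let $J=\frac12\|\chi\|^2+\frac12\int A_{ij}\mathcal R_i\phi\,\mathcal R_j\phi$. The contributions of $\partial_tA$, $r_1$ and $r_2$ to $dJ/dt$ are $O(\mathcal N)$. By \eqref{symbol}, the two coupling terms equal $\mp\langle\hat a_0\nabla\chi,\hat A\nabla\phi\rangle+O(\mathcal N)$, so their main parts cancel. We obtain
\begin{align*}
\frac d{dt}J&=-\mu_1\|\hat A\nabla\phi\|^2-\sum_{i=1,2}\nu_i\|\hat a_i\nabla\chi\|^2+O(\mathcal N),\\
\frac d{dt}\langle\phi,\chi\rangle&=-\langle\hat a_0\nabla\chi,\nabla\chi\rangle+\langle\hat A\nabla\phi,\hat a_0\nabla\phi\rangle+O\big(\|\nabla\phi\|\|\nabla\chi\|+\mathcal N\big).
\end{align*}
By Lemma \ref{Bernstein} and density, every $f\in L^2$ satisfies
\[
\|\hat Af\|\ge c\|f\|,\qquad\|\hat a_1f\|^2+\|\hat a_2f\|^2=\tfrac14\|f\|^2,\qquad\langle\hat a_0f,f\rangle\ge c\|f\|^2 .
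\]
In case (i), let $J_\delta=J+\delta\langle\phi,\chi\rangle$. In case (ii), where $\hat A=2k_1I$, let $J_\delta=J-\delta\langle\phi,\chi\rangle$. For $\delta>0$ small, $J_\delta$ is comparable to $\|Z\|^2$. In both cases, using $\|Z\|_4^2\le C\|Z\|\|\nabla Z\|$, we find
\[
\frac d{dt}J_\delta+c\|\nabla Z\|^2\le C\mathcal N\le\frac c2\|\nabla Z\|^2+CP^2J_\delta .
\]
Since $P^2$ is integrable and $J_\delta(0)=0$, we conclude that $Z=0$. This completes the proof of Theorem \ref{thm:weak}. \qed

\begin{thebibliography}{99}

\bibitem{BG} H. Brezis and T. Gallouet, \emph{Nonlinear Schr\"odinger evolution equations}, Nonlinear Anal. 4 (1980), 677--681.

\bibitem{Cal} A. P. Calder\'on, \emph{Commutators of singular integral operators}, Proc. Nat. Acad. Sci. U.S.A. 53 (1965), 1092--1099.

\bibitem{CW} C. Cao and J. Wu, \emph{Global regularity for the 2D MHD equations with mixed partial dissipation and magnetic diffusion}, Adv. Math. 226 (2011), 1803--1822.

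\bibitem{CWY} C. Cao, J. Wu and B. Yuan, \emph{The 2D incompressible magnetohydrodynamics equations with only magnetic diffusion}, SIAM J. Math. Anal. 46 (2014), 588--602.

\bibitem{CT} S. Chen and R. Triggiani, \emph{Proof of extensions of two conjectures on structural damping for elastic systems}, Pacific J. Math. 136 (1989), 15--55.

\bibitem{Er} J. L. Ericksen, \emph{Conservation laws for liquid crystals}, Trans. Soc. Rheology 5 (1961), 23--34.

\bibitem{GGX} J. Gao, B. Guo and X. Xi, \emph{Uniform regularity and vanishing viscosity limit for the nematic liquid crystal flows in three dimensional domain}, arXiv:1606.03914.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{Hong} M.-C. Hong, \emph{Global existence of solutions of the simplified Ericksen-Leslie system in dimension two}, Calc. Var. Partial Differential Equations 40 (2011), 15--36.

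\bibitem{HX} M.-C. Hong and Z. Xin, \emph{Global existence of solutions of the liquid crystal flow for the Oseen-Frank model in $\R^2$}, Adv. Math. 231 (2012), 1364--1400.

\bibitem{HLW} J. Huang, F. Lin and C. Wang, \emph{Regularity and existence of global solutions to the Ericksen-Leslie system in $\R^2$}, Comm. Math. Phys. 331 (2014), 805--850.

\bibitem{JXY} Q. Jiu, Y. Xie and Z. Yan, \emph{Global regularity for non-resistive or non-viscous MHD system on the torus}, arXiv:2602.04293.

\bibitem{JZ} Q. Jiu and J. Zhao, \emph{Global regularity of 2D generalized MHD equations with magnetic diffusion}, Z. Angew. Math. Phys. 66 (2015), 677--687.

\bibitem{LLZ} Z. Lei, D. Li and X. Zhang, \emph{Remarks of global wellposedness of liquid crystal flows and heat flows of harmonic maps in two dimensions}, Proc. Amer. Math. Soc. 142 (2014), 3801--3810.

\bibitem{LZ} Z. Lei and Y. Zhou, \emph{BKM's criterion and global weak solutions for magnetohydrodynamics with zero viscosity}, Discrete Contin. Dyn. Syst. 25 (2009), 575--583.

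\bibitem{Les} F. M. Leslie, \emph{Some constitutive equations for liquid crystals}, Arch. Rational Mech. Anal. 28 (1968), 265--283.

\bibitem{LTX} J. Li, E. S. Titi and Z. Xin, \emph{On the uniqueness of weak solutions to the Ericksen-Leslie liquid crystal model in $\R^2$}, Math. Models Methods Appl. Sci. 26 (2016), 803--822.

\bibitem{LLW} F. Lin, J. Lin and C. Wang, \emph{Liquid crystal flows in two dimensions}, Arch. Ration. Mech. Anal. 197 (2010), 297--336.

\bibitem{LL} F. Lin and C. Liu, \emph{Existence of solutions for the Ericksen-Leslie system}, Arch. Ration. Mech. Anal. 154 (2000), 135--156.

\bibitem{SK} Y. Shizuta and S. Kawashima, \emph{Systems of equations of hyperbolic-parabolic type with applications to the discrete Boltzmann equation}, Hokkaido Math. J. 14 (1985), 249--275.

\bibitem{WW} M. Wang and W. Wang, \emph{Global existence of weak solution for the 2-D Ericksen-Leslie system}, Calc. Var. Partial Differential Equations 51 (2014), 915--962; arXiv:1305.0622.

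\bibitem{WWZ} M. Wang, W. Wang and Z. Zhang, \emph{On the uniqueness of weak solution for the 2-D Ericksen-Leslie system}, Discrete Contin. Dyn. Syst. Ser. B 21 (2016), 919--941.

\bibitem{WZZ} W. Wang, P. Zhang and Z. Zhang, \emph{Well-posedness of the Ericksen-Leslie system}, Arch. Ration. Mech. Anal. 210 (2013), 837--855.

\bibitem{Wen} H. C. Wente, \emph{An existence theorem for surfaces of constant mean curvature}, J. Math. Anal. Appl. 26 (1969), 318--344.

\bibitem{Wu} Q. Wu, \emph{Global well-posedness and long-time behavior of the two-dimensional general Ericksen-Leslie system in the isotropic case under a magnetic field}, arXiv:2411.06748.

\end{thebibliography}

\end{document}
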